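\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exact $n$-Point Functions in the Brownian Loop Soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Camia, Gandolfi and Kleban showed that exponentials of the layering and winding numbers of the Brownian Loop Soup have conformally covariant correlation functions. We compute these functions in both models, for any number of points and arbitrary charges, in every simply connected domain and in the plane. The winding correlators are powers of a determinant of hypergeometric periods. The layering correlators are obtained by differentiating a Coulomb gas integral with respect to its coupling. All of them are real analytic. In the plane, the neutral winding correlators vanish like $(\log R)^{-\lambda}$ as the long-distance cutoff $R$ is removed, and we find the coefficient. We also prove the four-point formula of Gamsa and Cardy, and an $n$-point version of Schramm's left-passage formula for SLE$_{8/3}$.
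\end{abstract}

\section{Introduction}

\subsection{The Brownian Loop Soup}

Let closed Brownian paths of every size fall on the plane, each ignoring all the others, and mark a few points. Some loops enclose one of the points, some enclose several, and each loop turns a definite number of times around each point. This paper gives exact formulas for the joint statistics of these events, however many points are marked.

The ensemble in question is the Brownian Loop Soup (BLS) of Lawler and Werner \cite{LW}. In a domain $D$ it is the Poisson process with intensity $\lambda\mu_D$, where $\lambda>0$ and $\mu_D$ is the restriction to loops in $D$ of the conformally invariant measure
\[
\mu=\int_\C\int_0^\infty \frac{1}{2\pi t^2}\,\mu^{br}_{z,t}\,dt\,d^2z .
\]
Here $\mu^{br}_{z,t}$ is the law of the Brownian bridge of duration $t$ from $z$ to itself. We write $\theta_\gamma(z)$ for the winding number of a loop $\gamma$ around $z$, and $\hat\gamma$ for the complement of the unbounded component of $\C\setminus\gamma$. The loop \emph{covers} the points of $\hat\gamma$.

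\subsection{Motivation and earlier work}

Camia, Gandolfi and Kleban \cite{CGK} introduced two families of operators $e^{i\beta N(z)}$ in the BLS. In the \emph{winding model}, $N(z)$ is the sum of the winding numbers around $z$. In the \emph{layering model}, it is the sum of independent fair signs attached to the loops that cover $z$. Their main theorems state that the renormalized $n$-point functions exist and are conformally covariant, in bounded domains for both models and in the plane for the layering model. They left open whether these functions are analytic, and whether the winding correlators converge in the plane.

Exact values have since been found for small $n$. Han, Wang and Zinsmeister \cite{HWZ} computed the mass of the loops in the half-plane that cover two given points. They used the two-point formula for SLE$_{8/3}$ predicted by Simmons and Cardy \cite{SC} and proved by Beliaev and Johansson Viklund \cite{BV}. From this, Camia, Foit, Gandolfi and Kleban \cite{CFGK} obtained the layering 2-point function in the half-plane and the 2- and 3-point functions in the plane. Their 4-point function in the plane rests on a formula that Gamsa and Cardy \cite{GC} derived non-rigorously from the $O(n)$ model. For the winding model, Aru and Lupu \cite{AL} recently computed the 2-point function in a simply connected domain at $\beta=\pi$. We are not aware of rigorous formulas for more points.

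The form of our answers is suggested by the physics literature. Period determinants describe twist fields of a free boson \cite{DFMS,Kn,ADGN}, and Alekseev \cite{Al} used the Coulomb gas of \cite{DF} to predict multi-point passage probabilities of SLE$_{8/3}$. We also borrow several methods. The passage from SLE to bubbles to loops is the route of \cite{BV,HWZ}. The bubble measure plays the role of a stress-energy tensor, as in \cite{FW,CFGKT}. Differential equations for Coulomb gas integrals are checked by exhibiting total derivatives, as in \cite{Du,KP}.

\subsection{Correlation functions and loop masses}

Let $\bs z=(z_1,\dots,z_n)$ be distinct points, with $z_j=x_j+iy_j$. In the winding model put $a_j=\beta_j/2\pi$ modulo $1$. An operator with $a_j=0$ is trivial, so we take $0<a_j<1$. For a simply connected domain $D\neq\C$ and small $\delta>0$, define
\begin{align*}
F_D(\bs z)&=\mu_D\big(\diam\gamma\ge\delta,\ \gamma\text{ covers an odd number of the }z_j\big)+n\big(\tfrac15\log\delta-c\big),\\
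W_D(\bs z)&=\int_{\diam\gamma\ge\delta}\Big(1-\cos\sum_j2\pi a_j\theta_\gamma(z_j)\Big)d\mu_D+\sum_j\big(a_j(1-a_j)\log\delta-c(a_j)\big).
\end{align*}
We use two results of \cite{CGK}. First, these expressions do not depend on $\delta$ once it is small. Second, for a conformal map $f$,
\begin{equation}\label{cov}
\begin{split}
F_{f(D)}(f(\bs z))&=F_D(\bs z)+\tfrac15\sum_j\log|f'(z_j)|,\\
W_{f(D)}(f(\bs z))&=W_D(\bs z)+\sum_ja_j(1-a_j)\log|f'(z_j)|.
\end{split}
\end{equation}
This is stated in \cite{CGK} for bounded domains, and extends to unbounded ones by exhaustion and monotone convergence. We fix the constants $c$ and $c(a)$ by requiring that, for one point in the upper half-plane, $F_\HH(z)=\frac15\log2y$ and $W_\HH(z)=a(1-a)\log 2y$.

For even $n$, the same definition gives a finite $F_\C$, because the soup is thin \cite{NW}. We write $W_R$ for the analogue of $W_D$ in which $\mu_D$ is replaced by the restriction of $\mu$ to loops of diameter less than $R$.

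Let $s_j=-1$ if $\gamma$ covers $z_j$, and $s_j=1$ otherwise. The layering model involves the phases $e^{i\beta_j(1-s_j)/2}=e^{i\beta_j/2}(\cos\frac{\beta_j}2-is_j\sin\frac{\beta_j}2)$. The real part of their product is $\sum_S c_S\prod_{j\in S}s_j$, where $S$ runs over the subsets of $\{1,\dots,n\}$ and
\[
c_S=\cos\Big(\frac12\sum_j\beta_j-\frac\pi2|S|\Big)\prod_{j\in S}\sin\frac{\beta_j}2\prod_{j\notin S}\cos\frac{\beta_j}2,\qquad \sum_Sc_S=1.
\]
By the exponential formula for Poisson processes, the renormalized layering and winding correlators of \cite{CGK} are therefore
\begin{equation}\label{corr}
\phi_D(\bs z;\bs\beta)=\exp\Big(-2\lambda\sum_{S\ne\emptyset}c_S\,F_D\big((z_j)_{j\in S}\big)\Big),\qquad
\psi_D(\bs z;\bs\beta)=e^{-\lambda W_D(\bs z)} .
\end{equation}
Here each operator is normalized so that its 1-point function in $\HH$ is a pure power of $2y$. Under charge conservation, $\sum_j\beta_j\in2\pi\Z$, we have $c_S=0$ for odd $|S|$, and the first formula also holds for $D=\C$. The problem is thus to compute $F$ and $W$ in $\HH$ and in the plane.

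\section{Summary and results}

The following statements hold for all $n$, all charges and all $\lambda>0$.

\begin{itemize}
\item The winding correlator in $\HH$ is an explicit product of powers of distances times $|\det\Pi|^{-\lambda}$, where $\Pi$ is an $n\times n$ matrix of periods (Theorem~\ref{windH}). For two points, with $\rho=|z_1-z_2|/|z_1-\bar z_2|$, Euler's integral reduces it to
\[
\psi_\HH=\Big[(2y_1)^{a_1(1-a_1)}(2y_2)^{a_2(1-a_2)}\rho^{2a_1a_2}\,{}_2F_1(a_1,a_2;1;1-\rho^2)\Big]^{-\lambda}.
\]

\item In the plane, the winding correlators tend to zero even under charge conservation. After multiplication by $(\log R)^\lambda$ they converge to an explicit nonzero limit (Theorem~\ref{windC}). This answers the convergence question of \cite{CGK}.

\item The layering correlators are given by \eqref{corr} and
\[
F_\HH=-\frac2{15}\,\p_gZ_g\Big|_{g=2/3},\qquad F_\C=-\frac2{15}\,\p_gZ^\C_g\Big|_{g=2/3},
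\]
where $Z_g$ and $Z_g^\C$ are the explicit $n$-fold integrals \eqref{Zdef} and \eqref{ZC} (Theorems~\ref{layH} and~\ref{layC}).

\item In both models, the $n$-point functions are real analytic at all configurations of distinct points, in every simply connected domain and in the plane. This answers the analyticity question of \cite{CGK} for these domains.

\item The Gamsa--Cardy formula is correct (Theorem~\ref{four}). The 4-point function of \cite{CFGK} is therefore a theorem.

\item The joint law of the sides on which SLE$_{8/3}$ passes $n$ given points is explicit (Theorem~\ref{sle}).
\end{itemize}

\paragraph{Open questions:}
We do not treat multiply connected domains, where covering and winding depend on which boundary component is the outer one. In particular, we do not prove analyticity there. Nor do we decide whether the correlators satisfy all the axioms of a conformal field theory.

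\section{Loop masses and Brownian bubbles}

Put $(w_1,\dots,w_{2n})=(z_1,\dots,z_n,\bar z_1,\dots,\bar z_n)$ and $\p_j=\p/\p w_j$. Call a configuration \emph{generic} if the $x_j$ are distinct. Let $\sigma_j$ be the vertical segment $[\bar z_j,z_j]$.

Let $P_{z,x}$ be the law of Brownian motion from $z$ conditioned to leave $\HH$ at $x$. The Brownian bubble measure at $x\in\R$ is $\mu^{bub}_\HH(x)=\lim_{\epsilon\to0}\epsilon^{-2}P_{x+i\epsilon,x}$. It is invariant under time reversal and conformally covariant with weight $2$. Rooting each loop at its lowest point gives \cite[Section 4]{LW}
\begin{equation}\label{sweep}
\mu_\HH=\frac1\pi\int_0^\infty\!\!\int_\R\mu^{bub}_{\HH+iy}(x+iy)\,dx\,dy .
\end{equation}

Let $U$ be $F_\HH$ or $W_\HH$. Let $b(x)$ be the integral, against $\mu^{bub}_\HH(x)$, of the function of $\gamma$ that appears in the definition of $U$. The next lemma lets us recognize $U$ from $b$.

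\begin{lemma}\label{recog}
Suppose that for every $n$ (and all charges) $\tilde U$ is a smooth complex function of generic configurations in $\HH$, invariant under real translations, with the following properties.
\begin{itemize}
\item[(i)] There are constants $h_j$ such that, for almost every $x\in\R$,
\[
b(x)=\sum_{j=1}^{2n}\Big(\frac{h_j}{(x-w_j)^2}+\frac{\p_j\tilde U}{x-w_j}\Big).
\]
\item[(ii)] Let $\bs z'$ be $\bs z$ with $z_j$ deleted. If the real parts are fixed, $y_j\to0$, and $\bs z'$ converges in $\HH^{n-1}$, then $\Re\tilde U(\bs z)-\Re\tilde U(\bs z')-U(z_j)\to0$. (Here $\tilde U(\emptyset)=0$.)
\end{itemize}
Then $U=\Re\tilde U$ on generic configurations.
\end{lemma}

\begin{proof}
By (i), the residue theorem and translation invariance,
\[
\frac1\pi\int_\R b\,dx=2i\sum_{j\le n}\p_j\tilde U=\sum_{j\le n}\p_{y_j}\tilde U .
\]
Comparing with \eqref{sweep}, we see that $U-\Re\tilde U$ is invariant under vertical translations.

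Suppose that $z_j$ is strictly lower than the other points, and translate the configuration down until $y_j\to0$. The quantity $|U(\bs z)-U(\bs z')-U(z_j)|$ is at most a constant times the mass of the loops in $\HH$ that cover $z_j$ and another marked point. If we think of the boundary as moving up instead, these sets of loops have finite mass and decrease to the empty set. So $U$ also satisfies (ii), and $U=\Re\tilde U$ by induction on $n$.

Ties among the $y_j$ are removed by continuity. Indeed, $U$ is continuous by dominated convergence, since almost no loop passes through a given point.
\end{proof}

Any configuration in $\HH$ can be made generic by a M\"obius automorphism, and any configuration in $\C$ by a rotation. By \eqref{cov}, an analytic formula on generic configurations therefore determines the correlators everywhere and proves their analyticity.

\section{Correlators of the winding operator}

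\subsection{The winding model in the half-plane}

For generic $\bs z$, the function
\[
\omega(u)=\prod_{j=1}^n\frac1{u-\bar z_j}\Big(\frac{u-\bar z_j}{u-z_j}\Big)^{a_j}\qquad\text{(principal branches)}
\]
is holomorphic off the segments $\sigma_j$. Let $C_j$ be a thin counterclockwise loop around $\sigma_j$, and put
\[
\Pi_{jr}=\frac1{2\pi i}\oint_{C_j}u^{r-1}\omega(u)\,du,\qquad 1\le j,r\le n.
\]

\begin{theorem}\label{windH}
For generic $\bs z\in\HH^n$ we have $\det\Pi\ne0$ and
\begin{equation}\label{WH}
e^{W_\HH(\bs z)}=|\det\Pi|\ \prod_{j<l}|z_j-z_l|^{a_ja_l+(1-a_j)(1-a_l)}\prod_{j,l}|z_j-\bar z_l|^{a_j(1-a_l)} .
\end{equation}
Hence $\psi_D$ is real analytic for every simply connected $D\neq\C$.
\end{theorem}

\begin{proof}
\emph{Twisted harmonic functions.} Fix a real $x\notin\{x_1,\dots,x_n\}$, outside the loops $C_j$. Let $\Omega$ be $\omega$ times a rational function whose only possible finite pole is $x$. Suppose that $\Omega=O(1/u)$ at infinity, that it has no residue at $x$, and that its integral over each $C_j$ vanishes. By the residue theorem $\Omega=O(u^{-2})$. So $\Omega$ has a single-valued primitive $G$ off the segments, which is holomorphic at $\infty$ and continuous at their endpoints. Define
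\[
Y(z)=\frac{G(z)-G(\bar z)}{2i},\qquad z\in\HH .
\]
Along all of $\sigma_j$, the boundary values of $\Omega$ on the right are $\tau_j=e^{2\pi ia_j}$ times those on the left. The same is then true of $G-G(z_j)$, and hence of $Y$. Thus $Y$ continues to a multivalued harmonic function on $\HH\setminus\{z_1,\dots,z_n\}$, which is multiplied by $\tau_j^{-1}$ on a positive turn around $z_j$. Away from $x$ it satisfies $|Y(z)|\le C\,\Im z/(1+|z|^2)$.

If $\det\Pi=0$, we may take for $\Omega$ a nonzero polynomial of degree less than $n$ times $\omega$. Then $|Y|$ is bounded and subharmonic, and vanishes on $\R\cup\{\infty\}$. So $Y=0$, which contradicts $\p_zY=\Omega/2i$. Hence $\det\Pi\neq0$.

\emph{The candidate.} In Lemma~\ref{ward} take $g=\frac12$. Give charge $-a_j$ to $z_j$, charge $a_j-1$ to $\bar z_j$, and charge $1$ to $n$ further variables $u_j\in C_j$. Let $Z=(2\pi i)^{-n}\oint\Phi\,du$. By the Vandermonde identity, $|Z|$ is the right side of \eqref{WH}. Write $\langle\,\cdot\,\rangle$ for the average with respect to the complex weight $\Phi\,du$. Here $E(u)=\omega(u)\prod_j(u-u_j)$ and $J=E'/E$. Lemma~\ref{ward} with $\alpha=0$ gives
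\begin{equation}\label{Tw}
T(x):=\tfrac12\big\langle J(x)^2-J'(x)\big\rangle=\sum_{j=1}^{2n}\Big(\frac{h_j}{(x-w_j)^2}+\frac{\p_j\log Z}{x-w_j}\Big),
\end{equation}
with $h_j=h_{n+j}=-a_j(1-a_j)/2$. We will apply Lemma~\ref{recog} to $\tilde U=\log Z$.

\emph{The bubble mass.} Put
\[
\Xi(u,x)=\frac{\langle E(u)/E(x)\rangle}{u-x},\qquad \Omega(u)=\p_x\Xi(u,x).
\]
The integral of $\Xi$ over $u\in C_j$ vanishes, because the integrand is antisymmetric in $(u_1,\dots,u_n,u)$ and two of these variables run over $C_j$. Near $u=x$,
\[
\Xi=\frac1{u-x}+\langle J(x)\rangle+\frac12\langle J(x)^2+J'(x)\rangle(u-x)+\cdots,
\]
so that $\Omega=(u-x)^{-2}-T(x)+O(u-x)$. Thus $\Omega$ is of the type considered above. With $Y_0(z)=\Im z/|z-x|^2$, the ratio $Y/Y_0$ is bounded, and near $x$ it equals $1-T(x)|z-x|^2+O(|z-x|^3)$.

The law $P_{z,x}$ is the Doob transform of Brownian motion by $Y_0$. Under it, $Y/Y_0$ continued along the path is a bounded martingale. For $z$ near $x$ the limit of this martingale is $\chi=\exp(-2\pi i\sum_j a_j\theta_\gamma(z_j))$, where $\gamma$ is the path closed up by the segment $[x,z]$. Therefore
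\[
\epsilon^{-2}\int(1-\chi)\,dP_{x+i\epsilon,x}\longrightarrow T(x).
\]
The left side also converges to $\int(1-\chi)\,d\mu^{bub}_\HH(x)$. Indeed, $\chi$ depends only on the part of the path after its first exit from a small fixed half-disc about $x$, and the rescaled law of this part converges in total variation. By time reversal we may replace $\chi$ by its real part. So $b=T$, and \eqref{Tw} is condition (i).

\emph{The boundary limit.} As $y_j\to0$, the function $\omega(u)$ tends to $\omega'(u)/(u-x_j)$ on the contours, where $\omega'$ denotes the function attached to $\bs z'$. Taking the residue at $u_j=x_j$ gives
\[
|\det\Pi(\bs z)|\to|\det\Pi(\bs z')|\prod_{l\ne j}|x_j-z_l|^{-1}.
\]
In \eqref{WH} the exponents attached to a pair $j\neq l$ add up to $1$, so they cancel the last product. This proves (ii).
\end{proof}

\subsection{The winding model in the plane}

Suppose that $k=\sum_ja_j$ is an integer, and define
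\[
\G(\bs a)=\prod_{j<l}|z_j-z_l|^{2a_ja_l}\ \det\Big(\frac1\pi\int_\C u^r\bar u^s\prod_j|u-z_j|^{-2a_j}\,d^2u\Big)_{0\le r,s\le k-2}.
\]
An empty determinant equals $1$. We write $\bs1-\bs a$ for the charges $1-a_j$, whose sum is $n-k$.

\begin{theorem}\label{windC}
If $\sum_ja_j\in\Z$, then
\begin{equation}\label{WC}
\lim_{R\to\infty}(\log R)^\lambda\,e^{-\lambda W_R(\bs z)}=\Big(4\,\G(\bs a)\,\G(\bs 1-\bs a)\prod_j\frac{\sin\pi a_j}\pi\Big)^{-\lambda/2}.
\end{equation}
The limit is positive and real analytic.
\end{theorem}

The identity $\G(\bs a)=\G(\bs1-\bs a)\prod_j\Gamma(1-a_j)/\Gamma(a_j)$ of Baseilhac and Fateev \cite{BF}, which we do not need below, shortens the right side to $\big(2\G(\bs a)/\prod_j\Gamma(1-a_j)\big)^{-\lambda}$. The logarithm reflects the $\log\log R$ divergence of the mass of loops that hit two given sets \cite{FL}.

\begin{proof}
By a rotation and a relabeling we may assume $x_1<\dots<x_n$. We first find the asymptotics of $W_\HH(\bs z+iL/2)$ as $L\to\infty$. Translate so that $\sigma_j$ joins $z_j$ to $\bar z_j-iL$, and put $v=u+iL$.

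\emph{Asymptotics of the periods.} The residue at infinity gives $\sum_j\Pi_{jr}=\delta_{rn}$. So $\det\Pi$ equals its minor with $j,r\le n-1$, which involves the polynomials of degree at most $n-2$. For these we use the basis
\[
u^rv^{n-k}\ \ (0\le r\le k-2),\qquad u^kv^s\ \ (0\le s\le n-k-2),\qquad u^{k-1}v^{n-k}-u^kv^{n-k-1}.
\]
Up to sign, its determinant is the resultant of $u^k$ and $v^{n-k}$, which has modulus $L^{k(n-k)}$. This cancels the last product in \eqref{WH}, which is $L^{k(n-k)}(1+o(1))$.

Cut the plane along the downward rays from the $z_j$. On the cut plane consider the $n-2$ closed forms
\begin{equation}\label{forms}
u^r\prod_j(u-z_j)^{-a_j}du,\qquad \overline{u^s\prod_j(u-z_j)^{a_j-1}du},
\end{equation}
with $r,s$ as above and all arguments in $(-\frac\pi2,\frac{3\pi}2)$. Each form is $O(|u|^{-2})$ at infinity, and on the $j$th ray its right boundary value is $\tau_j$ times its left one. For a primitive $f$ of such a form, let $f_j$ be its limit at infinity between rays $j$ and $j+1$. Let $f_0=f_n$ be its limit at infinity outside all the rays.

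By dominated convergence, the integral over $C_j$ of $u^rv^{n-k}\omega$ tends to $f_{j-1}-f_j$, where $f$ is a primitive of the first form in \eqref{forms}. The reflection that exchanges the two ends of the segments shows that the integral of $u^kv^s\omega$ tends to $f_j-f_{j-1}$, where $f$ is a primitive of the second form.

For the last basis element, put $\Lambda_j=\tau_1\cdots\tau_j$, so that $\Lambda_0=\Lambda_n=1$. On the right and left sides of $\sigma_j$, away from its ends, $u^kv^{n-k}\omega$ equals $\Lambda_j$ and $\Lambda_{j-1}$ respectively, up to an error $O(1/|u|+1/|v|)$. The integrand is this function times $1/u-1/v$. Its integral over $C_j$ is thus $-2(\Lambda_j-\Lambda_{j-1})\log L+O(1)$.

Let $N$ be the $n\times n$ matrix with rows $j=0,\dots,n-1$, whose columns are $(1)$, $(\Lambda_j)$ and the $n-2$ vectors $(f_j)$. We have shown that, locally uniformly in $\bs z$,
\begin{equation}\label{asym}
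\frac{e^{W_\HH(\bs z+iL/2)}}{\log L}\to\frac{2\,|\det N|}{(2\pi)^{n-1}}\prod_{j<l}|z_j-z_l|^{a_ja_l+(1-a_j)(1-a_l)} .
\end{equation}

\emph{The bilinear relation.} Let $f,\tilde f$ be two of the primitives, and apply Stokes' theorem to $f\,\overline{d\tilde f}$ on the cut plane. The contributions of $(f-f(z_j))\,\overline{d\tilde f}$ from the two sides of the $j$th ray cancel, because $|\tau_j|=1$. Also $f_j-f(z_j)=\tau_j(f_{j-1}-f(z_j))$. Hence
\[
\int_\C df\wedge\overline{d\tilde f}=\sum_{j=1}^n\frac{f_j-\tau_jf_{j-1}}{1-\tau_j}\,\overline{(\tilde f_j-\tilde f_{j-1})} .
\]
The right side is a sesquilinear form on $\C^n$. It vanishes when either argument is $(1)$ or $(\Lambda_j)$. On the coordinate vectors $1,\dots,n-2$ it is $i/2$ times a Hermitian tridiagonal matrix. That matrix has diagonal entries $\cot\pi a_j+\cot\pi a_{j+1}$, and its $(j-1,j)$ entry has modulus $1/\sin\pi a_j$. By the three-term recurrence, its determinant is
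\[
\frac{\sin\pi(a_1+\dots+a_{n-1})}{\prod_{j<n}\sin\pi a_j}=\pm\frac{\sin\pi a_n}{\prod_{j<n}\sin\pi a_j}.
\]
Together with $(1)$ and $(\Lambda_j)$, these coordinate vectors form a basis whose determinant has modulus $2\sin\pi a_n$. So the Gram determinant of the forms \eqref{forms} has modulus $|\det N|^2/\prod_j2\sin\pi a_j$.

On the other hand, this Gram matrix is block diagonal. The modulus of its determinant is $(2\pi)^{n-2}$ times the product of the determinants in $\G(\bs a)$ and $\G(\bs1-\bs a)$. The limit in \eqref{asym} is therefore
\[
2\Big(\G(\bs a)\,\G(\bs1-\bs a)\prod_j\frac{\sin\pi a_j}{\pi}\Big)^{1/2}.
\]
It is positive, and it is analytic because the entries of $N$ are.

\emph{The diameter cutoff.} The map $z\mapsto\frac{iR}2\frac{R-iz}{R+iz}$ sends the disc $D_R=\{|z|<R\}$ onto $\HH$. On compact sets it equals $z+iR/2+O(1/R)$. By \eqref{cov}, $e^{W_{D_R}}/\log R$ has the same limit as in \eqref{asym}. The integrand defining $W$ is nonnegative, and vanishes unless a marked point is covered. Hence $W_{D_{R/2}}\le W_R\le W_{D_{2R}}$ for large $R$, which gives \eqref{WC}.
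\end{proof}

\section{Correlators of the layering operator}

\subsection{A Coulomb gas integral}

If $\Re\xi\neq0$, let $[\xi]$ be whichever of $\pm\xi$ has positive real part. Its powers are taken with the principal branch. Let $g$ lie in a small complex neighborhood of $2/3$, and put $B_g=\Gamma(1-g)^2/\Gamma(2-2g)$. For generic $\bs z\in\HH^n$ and a symmetric polynomial $f$, define
\begin{equation}\label{Zdef}
Z_g[f]=B_g^{-n}\int_{\sigma_1\times\dots\times\sigma_n}f(\bs u)\prod_{j<l}K_{jl}^g\ \prod_j\frac{(2y_j)^{g/2}\,|du_j|}{|u_j-z_j|^g\,|u_j-\bar z_j|^g},
\end{equation}
where
\[
K_{jl}^g=\frac{|z_j-z_l|^g\,|z_j-\bar z_l|^g\,[u_j-u_l]^{2g}}{[u_j-z_l]^g\,[u_j-\bar z_l]^g\,[u_l-z_j]^g\,[u_l-\bar z_j]^g}.
\]
We write $Z_g=Z_g[1]$, which is real for real $g$. As $y_j\to0$ we have $K^g_{jl}\to1$ uniformly for all $l$. Therefore, in the setting of Lemma~\ref{recog}(ii) and uniformly in $g$,
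\begin{equation}\label{decouple}
(2y_j)^{3g/2-1}Z_g(\bs z)-Z_g(\bs z')\to0 .
\end{equation}

Up to a constant phase, the weight in \eqref{Zdef} is the function $\Phi$ of Lemma~\ref{ward}, with charges $1$ at the $u_j$ and $-\frac12$ at the $w_j$. Each segment can be replaced by a thin Pochhammer contour around its endpoints, at the price of a factor that depends only on $g$. This shows that $Z_g[f]$ is holomorphic in $g$ and in the $2n$ variables $w_j$. It also shows that total $u_j$-derivatives of $\Phi$ times rational functions, with poles off the contours, integrate to zero.

Put $h=(3g-2)/4$ and $Q(x)=\prod_j(x-u_j)$. For real $x$ define
\[
M_g(x)=\frac{Z_g[Q(x)]}{\prod_j|x-z_j|},\qquad \T(x)=\sum_{j=1}^{2n}\Big(\frac h{(x-w_j)^2}+\frac{\p_j}{x-w_j}\Big),\qquad \iota_x(\zeta)=-\frac1{\zeta-x}.
\]

\begin{lemma}\label{props}
\begin{itemize}
\item[(a)] $Z_g[f]$ extends to a real analytic function on all configurations of distinct points in $\HH$.
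\item[(b)] $g\,\p_x^2M_g=\T(x)M_g$.
\item[(c)] As $x\to\infty$ we have $M_g=Z_g+m_gx^{-2}+O(x^{-3})$ for some function $m_g(\bs z)$. For all real $x$,
\[
\T(x)Z_g(\bs z)=(6g-4)\,m_g(\iota_x\bs z)\prod_j|\iota_x'(z_j)|^{2h}.
\]
\item[(d)] $Z_{2/3}\equiv1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We can continue $Z_g[f]$ along any path of configurations by deforming the segments into disjoint arcs. After a small perturbation, the path leaves the generic set only at points where exactly two real parts agree, say $x_j=x_l$ with $y_j>y_l$. It suffices to compare the continuations from the two sides at such a point. In one of them $\sigma_j$ makes a detour to the left of $\sigma_l$, and in the other to the right.

Let $q=(u_j-u_l)^2/((u_j-z_l)(u_j-\bar z_l))$. The integrand contains the branch of $q^g$ that is single-valued for $u_j\notin\sigma_l$ and equals $1$ at infinity. The other factors are holomorphic for $u_j$ near $\sigma_l$, and are the same in both continuations. The difference of the two is therefore an integral in which $u_j$ runs around $\sigma_l$.

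Shrink this loop onto $\sigma_l$. The boundary values of $q^g$ on the two sides are $|q|^ge^{\pm i\pi g\varsigma}$, where $\varsigma$ is the sign of $\Im(u_j-u_l)$. So the integrand becomes $\varsigma$ times a symmetric function of $(u_j,u_l)\in\sigma_l^2$, and the integral vanishes.

(b) We have $M_g=Z_g[E(x)]$, so this is Lemma~\ref{ward} with $\alpha=1$. It extends to all real $x$ and all configurations by analyticity.

(c) Let $A(u)=\prod_{j\le2n}(u-w_j)$ and $p_1=\sum_j u_j-\frac12\sum_j w_j$. Taking logarithmic derivatives, we find
\[
\sum_j\frac{\p}{\p u_j}\Big(\frac{A(u_j)}{Q'(u_j)^2}\,\Phi\Big)=(1-g)\,\Phi\sum_j\operatorname*{Res}_{u=u_j}\frac{A(u)}{Q(u)^2}=2(1-g)\,p_1\Phi .
\]
Hence $Z_g[p_1]=0$. Since $E=1-p_1/x+\cdots$, we can write $M_g=Z_g+m_gx^{-2}+m_g'x^{-3}+\cdots$. Since $J=p_1/x^2+\cdots$, Lemma~\ref{ward} with $\alpha=0$ gives $\T(x)Z_g=O(x^{-4})$.

Now expand $\T(x)=\sum_{r\ge-1}L_rx^{-r-2}$, where $L_r=\sum_j(w_j^{r+1}\p_j+(r+1)hw_j^r)$. We have just seen that $L_{-1}$, $L_0$ and $L_1$ annihilate $Z_g$. The coefficient of $x^{-4}$ in (b) gives
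\[
6g\,m_g=L_2Z_g+L_0m_g+L_{-1}m_g'.
\]
Translation invariance of $M_g$ gives $L_{-1}m'_g=2m_g$. Its homogeneity, of degree $-2nh$, gives $L_0m_g=2m_g$. Thus $\lim_{x\to\infty}x^4\T(x)Z_g=L_2Z_g=(6g-4)m_g$.

By (a) and the vanishing of $L_{-1}Z_g$, $L_0Z_g$ and $L_1Z_g$, we have $Z_g(\bs z)=Z_g(\iota\bs z)\prod_j|\iota'(z_j)|^{2h}$ for every M\"obius automorphism $\iota$ of $\HH$. Moreover,
\[
\frac{\iota'(t)^2}{(\iota(t)-\iota(w))\,\iota'(w)}-\frac1{t-w}
\]
is a quadratic polynomial in $w$. It follows that
\[
(\T(t)Z_g)(\bs z)=\iota'(t)^2\,(\T(\iota(t))Z_g)(\iota\bs z)\prod_j|\iota'(z_j)|^{2h}.
\]
Take $\iota=\iota_x$, for which $\iota'(t)^2=\iota(t)^4$, and let $t\to x$.

(d) At $g=2/3$ we have $h=0$, and (c) says that $\sum_j\p_jZ_{2/3}/(x-w_j)=0$ for all $x$. So $Z_{2/3}$ is constant. By \eqref{decouple} the constant is $1$.
\end{proof}

\subsection{Left passage of SLE$_{8/3}$}

\begin{theorem}\label{sle}
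Consider chordal SLE$_{8/3}$ in $\HH$ from $x$ to $\infty$. Let $s_j=1$ if $z_j$ lies to the left of the curve, and $s_j=-1$ otherwise. Then
\[
\mathbb E\big[s_1\cdots s_n\big]=M_{2/3}(x).
\]
\end{theorem}

Applied to all subsets of the points, this gives the joint law of the $s_j$. The cases $n=1$ and $n=2$ are the results of \cite{Sch} and \cite{BV}.

\begin{proof}
Let $\rho(u,z)=|u-z|/|u-\bar z|$ be the pseudo-hyperbolic metric on $\HH$, and suppose that $\rho(z_j,z_l)\ge\delta$ for $j\neq l$. We claim that for generic $\bs z$ and $g=2/3$, the total variation of the complex measure in \eqref{Zdef} is at most a constant $C(n,\delta)$.

Label the points so that $y_1\ge\dots\ge y_n$. Write $u_j=x_j+iy_jt_j$ and $u_j^*=x_j+iy_j|t_j|$. Up to a constant, the measure is $\prod_{j<l} K_{jl}^{2/3}\prod_j(1-t_j^2)^{-2/3}dt_j$ on $[-1,1]^n$. For $j<l$ we have
\[
|u_l^*-z_j|\ge|z_l-z_j|,\qquad |u_l^*-\bar z_j|\ge\tfrac12|z_l-\bar z_j|,\qquad |u_j-u_l|\le|u_j^*-\bar z_l| .
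\]
These give $|K_{jl}|\le2/\rho(u_j^*,z_l)$. Also $1-t_j^2\ge\rho(u_j^*,z_j)$. So the density is bounded by a constant times
\[
\prod_j\prod_{l\ge j}\rho(u_j^*,z_l)^{-2/3}.
\]
For each $j$, at most one of the distances $\rho(u_j^*,z_l)$ is below $\delta/2$. For $l\ge j$, each of them is at least $\frac12\big||t_j|-y_l/y_j\big|$. The integral over each $t_j$ is thus uniformly bounded, which proves the claim.

Put $\cos\vartheta_j=(x-x_j)/|x-z_j|$ and $\sin\vartheta_j=y_j/|x-z_j|$. The number $(x-u_j)/|x-z_j|$ has modulus at most $1$, and differs from $\cos\vartheta_j$ by at most $\sin\vartheta_j$. By the claim and Lemma~\ref{props}(d),
\begin{equation}\label{bound}
\Big|M_{2/3}(x)-\prod_j\cos\vartheta_j\Big|\le C(n,\delta)\sum_j\sin\vartheta_j .
\end{equation}
By continuity, a bound of this form holds for non-generic configurations too.

Now evaluate $M_{2/3}$ at the driving function of the SLE and at the images of the $z_j$ under the Loewner maps. By Lemma~\ref{props}(a), (b) and It\^o's formula, this is a local martingale. By the Schwarz--Pick lemma the distances $\rho$ between the images do not decrease, so \eqref{bound} holds at all times with the same $\delta$. Hence the martingale is bounded. Finally, $\cos\vartheta_j\to s_j$ almost surely as time tends to infinity \cite[Lemma 3]{Sch}. By \eqref{bound} the martingale converges to $s_1\cdots s_n$.
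\end{proof}

\subsection{The layering model in the half-plane}

\begin{theorem}\label{layH}
For all distinct $z_1,\dots,z_n\in\HH$,
\[
F_\HH(\bs z)=-\frac2{15}\,\p_gZ_g(\bs z)\Big|_{g=2/3}.
\]
Hence $\phi_D$ is real analytic for every simply connected $D\neq\C$.
\end{theorem}

\begin{proof}
Call the right side $\tilde F$. The map $\iota_x$ sends SLE$_{8/3}$ from $x-\epsilon$ to $x$ to SLE$_{8/3}$ from $1/\epsilon$ to $\infty$. The points enclosed by the first curve go to the right of the second. By Lemma~\ref{bubble}, Theorem~\ref{sle} and Lemma~\ref{props}(c), (d),
\[
b(x)=\frac85\lim_{\epsilon\to0}\frac{1-M_{2/3}(1/\epsilon;\iota_x\bs z)}{2\epsilon^2}=-\frac45\,m_{2/3}(\iota_x\bs z).
\]
On the other hand, differentiate the identity in Lemma~\ref{props}(c) at $g=2/3$, where $h=0$, $\p_gh=\frac34$ and $Z_g=1$. After multiplying by $-\frac2{15}$ we obtain
\[
\sum_{j=1}^{2n}\Big(-\frac1{10(x-w_j)^2}+\frac{\p_j\tilde F}{x-w_j}\Big)=-\frac45\,m_{2/3}(\iota_x\bs z).
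\]
This proves condition (i) of Lemma~\ref{recog}. Condition (ii) is the $g$-derivative of \eqref{decouple}, which we may take by Cauchy's formula. So $F_\HH=\tilde F$ on generic configurations, and hence everywhere by continuity.
\end{proof}

\subsection{The layering model in the plane}

Let $n$ be even and $\bs z\in\C^n$ generic. For $S\subset\{1,\dots,n\}$ with $|S|=n/2$, put $u_j=z_j-it_j$ and
\[
I_S=\int_{(0,\infty)^S}\ \prod_{\substack{j<l\\ j,l\in S}}[u_j-u_l]^{2g}\ \prod_{j\in S}\Big(t_j^{-g}\prod_{l\ne j}[u_j-z_l]^{-g}\,dt_j\Big).
\]
In the last product $l$ runs over all the other marked points. For real $g$ near $2/3$, define
\begin{equation}\label{ZC}
Z^\C_g=B_g^{-n}\prod_{j<l}|z_j-z_l|^g\sum_{|S|=n/2}I_S\,\overline{I_{S^c}} .
\end{equation}

\begin{theorem}\label{layC}
For even $n$ and generic $\bs z\in\C^n$,
\[
F_\C(\bs z)=-\frac2{15}\,\p_gZ^\C_g(\bs z)\Big|_{g=2/3}.
\]
Hence $\phi_\C$ is real analytic whenever $\sum_j\beta_j\in2\pi\Z$.
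\end{theorem}

\begin{proof}
By monotone convergence, $F_\C(\bs z)=\lim_{L\to\infty}F_\HH(\bs z+iL/2)$. So we study $Z_g(\bs z+iL/2)$. In the estimates below, $g$ stands for $\Re g\in(\frac12,1)$.

Cut each segment at its midpoint. Let $S$ be the set of $j$ for which $u_j$ lies in the upper half, and write $|S|=n/2+d$. Let $t_j$ be the distance from $u_j$ to the nearer end of $\sigma_j$, and put $r_j=1+t_j$. Three kinds of factors produce powers of $L$:
\begin{itemize}
\item pairs of marked points in opposite halves give $L^{gn^2/2}$;
\item the $u_j$ with the marked points in the opposite half give $L^{-gn^2}$;
\item pairs $u_j,u_l$ in opposite halves give at most $L^{2g(n^2/4-d^2)}$.
\end{itemize}
So the integrand is bounded by
\[
C\,L^{-2gd^2}\prod_jt_j^{-g}r_j^{-g(n-1)}\prod_{\substack{j<l\\ \text{same half}}}\max(r_j,r_l)^{2g}.
\]

By symmetry we may assume $d\ge0$. At infinity, the $i$th largest $r_j$ in the upper half carries the exponent $2g(d-i)$. In the lower half it carries $2g(-d-i)$. Only the first $d$ variables of the upper half are not integrable, and together they contribute $O(L^{d+gd(d-1)})$. For $d\geq1$ the total is $O(L^{d-gd-gd^2})$, which tends to $0$.

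For $d=0$ we use dominated convergence. In each $K_{jl}^g$ the large factors are asymptotic to powers of $L$ and $\pm iL$, and their phases cancel. What remains is the term of \eqref{ZC} indexed by $S$.

Thus $Z_g(\bs z+iL/2)\to Z_g^\C(\bs z)$. The estimates are uniform when $g$, the $z_j$ and the $\bar z_j$ vary independently in small complex discs. The limit is therefore holomorphic in these variables, and all derivatives converge. The result now follows from Theorem~\ref{layH}.
\end{proof}

For $n=2$, beta integrals give $Z^\C_g=-|z_1-z_2|^{2-3g}/(2\cos\pi g)$. Hence
\begin{equation}\label{two}
F_\C(z_1,z_2)=\frac25\Big(\log|z_1-z_2|+\frac\pi{\sqrt3}\Big),
\end{equation}
in agreement with \cite{CFGK}.

\subsection{The $4$-point function in the layering model}

Write $z_{jl}=z_j-z_l$ and $\eta=z_{12}z_{34}/(z_{13}z_{24})$, and put
\[
P(\eta)=\eta\,{}_3F_2\big(1,1,\tfrac43;2,\tfrac53;\eta\big),\qquad \mathcal C(\eta)=\frac1{B_{2/3}}\int_0^\eta\frac{dt}{(t(1-t))^{2/3}} .
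\]

\begin{theorem}\label{four}
For $0<|\eta|<1$, and elsewhere by analytic continuation,
\[
F_\C(z_1,z_2,z_3,z_4)=\frac25\Big(\log|z_{12}z_{34}(1-\eta)|+\Re P(\eta)+\frac{2\pi}{\sqrt3}\big(1-|\mathcal C(\eta)|^2\big)\Big).
\]
\end{theorem}

\begin{proof}
We establish the differential equation assumed in \cite{GC}, and then solve it as they do. Apply Lemma~\ref{ward} to all the variables except $w_2$, with $x=w_2$ and $\alpha=-g$. This gives
\[
\frac1g\,\p_2^2Z_g=\sum_{j\ne2}\Big(\frac h{(w_2-w_j)^2}+\frac{\p_j}{w_2-w_j}\Big)Z_g .
\]
Differentiate at $g=2/3$ and pass to the plane as in Theorem~\ref{layC}. The terms with $j>n$ disappear, leaving
\begin{equation}\label{bpz}
\frac32\,\p_{z_2}^2F_\C=\sum_{j\ne2}\Big(\frac{\p_{z_j}F_\C}{z_2-z_j}-\frac1{10(z_2-z_j)^2}\Big).
\end{equation}

The measure induced by $\mu$ on outer boundaries is M\"obius invariant \cite{We}. For even $n$, the parity event does not depend on which side of the outer boundary is called the inside. So $F_\C$ obeys \eqref{cov} for all M\"obius maps. Let $f(\eta)$ be the limit of $F_\C(0,\eta,1,z_4)-\frac25\log|z_4|$ as $z_4\to\infty$. Eliminating $\p_{z_1}$ and $\p_{z_3}$ by translation and scale covariance turns \eqref{bpz} into
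\[
\frac32\,\p_\eta^2f+\Big(\frac1\eta+\frac1{\eta-1}\Big)\p_\eta f=-\frac1{10\,\eta^2(1-\eta)^2}.
\]

The series $P$ satisfies $\frac32\eta(1-\eta)P''+(1-2\eta)P'=1$, and the homogeneous equation has the solutions $1$ and $\mathcal C$. It follows that $\frac25(\log|\eta(1-\eta)|+\Re P)$ is a particular solution of the equation for $f$. Since $f$ is real analytic and real, it differs from this solution by a Hermitian form in $(1,\mathcal C)$. Single-valuedness around $0$ excludes the mixed terms. So
\[
f=\tfrac25\big(\log|\eta(1-\eta)|+\Re P\big)+k_0+k_1|\mathcal C|^2 .
\]

We have $\mathcal C(1-\eta)=1-\mathcal C(\eta)$. The equation for $P$ is invariant under $\eta\to1-\eta$, so $P(1-\eta)=P(\eta)+P(1)(1-2\mathcal C(\eta))$. Moreover,
\[
P'(\eta)={}_2F_1\big(1,\tfrac43;\tfrac53;\eta\big)\sim\frac{2\,\Gamma(2/3)^2}{\Gamma(1/3)}\,(1-\eta)^{-2/3}\quad\text{as }\eta\to1 .
\]
Comparing singular terms gives $P(1)=\Gamma(\frac13)\Gamma(\frac23)=2\pi/\sqrt3$. The symmetry $f(1-\eta)=f(\eta)$ now forces $k_1=-\frac25P(1)$.

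Finally, $F_\C(z_1,z_2)+F_\C(z_3,z_4)-F_\C(z_1,\dots,z_4)$ is twice the mass of the loops that cover exactly one point of each pair. By thinness and dominated convergence, it tends to $0$ as $z_2\to z_1$. With \eqref{two}, this gives $k_0=\frac25\cdot\frac{2\pi}{\sqrt3}$.
\end{proof}

\section{Conclusions}

Both models are exactly solvable, and for the same reason. The mass of Brownian bubbles is a rational function of the root, and it coincides with the stress-energy tensor of a Coulomb gas with one screening charge on each segment $[\bar z_j,z_j]$. For windings, the gas is a determinant. For layering, it is identically $1$ at $g=2/3$, and the loop mass is its first variation.

Fourier inversion on $\{\pm1\}^n$ expresses the mass of the loops that cover any prescribed nonempty subset of the marked points, and no others, through the functions $F_D$. So the formulas also determine the correlators when the signs are replaced by other independent marks. It would be natural to use them to study operator product expansions and reflection positivity, and to look for their counterparts on multiply connected domains.

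\section{Appendix. Coulomb gases and bubbles: two lemmas}

The first lemma is the standard Ward identity for the Coulomb gas \cite{DF,Du}.

\begin{lemma}\label{ward}
Let the variables $\xi_i$ carry charges $e_i$, and put
\[
\Phi=\prod_{i<l}(\xi_i-\xi_l)^{2ge_ie_l},\qquad E(x)=\prod_i(x-\xi_i)^{e_i},\qquad J=E'/E .
\]
Let $h(e)=ge^2+(1-g)e$. Then for every $\alpha$,
\[
\sum_i\Big(\frac{h(e_i)}{(x-\xi_i)^2}+\frac{\p_{\xi_i}}{x-\xi_i}\Big)E^\alpha\Phi=\big(gJ^2+(\alpha+g-1)J'\big)E^\alpha\Phi .
\]
The terms with $e_i=1$ are total derivatives in $\xi_i$. The right side equals $g\,\p_x^2(E\Phi)$ if $\alpha=1$, and $g^{-1}\p_x^2(E^{-g}\Phi)$ if $\alpha=-g$.
\end{lemma}

\begin{proof}
Combining the two terms that belong to each pair, we find
\[
\sum_i\frac{\p_{\xi_i}\log\Phi}{x-\xi_i}=\sum_{i<l}\frac{2ge_ie_l}{(x-\xi_i)(x-\xi_l)}=gJ^2-\sum_i\frac{ge_i^2}{(x-\xi_i)^2}.
\]
Also $\sum_i(\p_{\xi_i}\log E)/(x-\xi_i)=-\sum_i e_i/(x-\xi_i)^2=J'$. Adding these gives the identity. The remaining statements follow from $h(1)=1$ and $(E^\alpha)''=(\alpha^2J^2+\alpha J')E^\alpha$.
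\end{proof}

The second lemma is the relation between SLE$_{8/3}$ and Brownian bubbles used in \cite{BV,HWZ}. We include a proof for the events that we need.

\begin{lemma}\label{bubble}
Let $X_\epsilon$ be the closed region enclosed by $[x-\epsilon,x]$ and an SLE$_{8/3}$ in $\HH$ from $x-\epsilon$ to $x$. Let $V\subset\HH$ be finite and $\emptyset\neq S\subset V$. Then
\[
\lim_{\epsilon\to0}\frac8{5\epsilon^2}\,\mathbb P(X_\epsilon\cap V=S)=\mu^{bub}_\HH(x)\big(\hat\gamma\cap V=S\big).
\]
\end{lemma}

\begin{proof}
Let $\nu_\epsilon$ be $\frac85\epsilon^{-2}$ times the law of $X_\epsilon$, and let $\nu$ be the image of $\mu^{bub}_\HH(x)$ under $\gamma\mapsto\hat\gamma$. By a \emph{path} we mean a polygonal arc in $\HH$ that ends on $\R\setminus\{x\}$.

Remove finitely many paths from $\HH$. The component $D$ adjacent to $x$ is simply connected. Let $\Psi:D\to\HH$ be conformal with $\Psi(x)$ finite, and let $\mathcal S$ be its Schwarzian derivative at $x$. By \cite{LSW}, the SLE stays in $D$ with probability
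\[
\Big(\frac{\epsilon^2\,\Psi'(x)\Psi'(x-\epsilon)}{(\Psi(x)-\Psi(x-\epsilon))^2}\Big)^{5/8}=1+\frac5{48}\,\mathcal S\,\epsilon^2+o(\epsilon^2).
\]
The bubbles that leave $D$ have mass $-\mathcal S/6$ \cite{LW}. By inclusion--exclusion, $\nu_\epsilon\to\nu$ on the ring generated by the events ``the set meets a given path''.

We also have convergence on the event that a single point $z$ is covered. By M\"obius covariance, its $\nu$-mass is a constant times $(\Im z)^2/|z-x|^4$. By \eqref{sweep} and $F_\HH(z)=\frac15\log(2\Im z)$, the constant is $\frac25$. Schramm's formula \cite{Sch} gives $\mathbb P(z\in X_\epsilon)=\frac12(1-\cos\vartheta)$, where $\vartheta$ is the angle that $[x-\epsilon,x]$ subtends at $z$. This is asymptotic to $\epsilon^2(\Im z)^2/(4|z-x|^4)$, and $\frac85\cdot\frac14=\frac25$.

Enumerate the paths that start at $z$ and whose other vertices are rational. Let $A_N(z)$ be the event that the set meets the first $N$ of them. It contains the event that $z$ is covered, and for bubbles it decreases to that event as $N\to\infty$. By the two convergence statements above,
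\[
\lim_{N\to\infty}\lim_{\epsilon\to0}\nu_\epsilon\big(A_N(z)\text{ occurs and }z\text{ is not covered}\big)=0 .
\]
We may therefore replace ``$z$ is covered'' by $A_N(z)$ for every $z\in V$, with an error that vanishes as $N\to\infty$. The resulting event lies in the ring on which $\nu_\epsilon\to\nu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} O.~Alekseev, \emph{Multi-point passage probabilities and Green's functions for SLE$_{8/3}$}, arXiv:2102.05974.

\bibitem{AL} J.~Aru and T.~Lupu, \emph{Renormalised two-point functions of CLE$_4$ gaskets}, arXiv:2604.15146.

\bibitem{ADGN} J.~Atick, L.~Dixon, P.~Griffin and D.~Nemeschansky, \emph{Multiloop twist field correlation functions for $\Z_N$ orbifolds}, Nucl. Phys. B 298 (1988).

\bibitem{BF} P.~Baseilhac and V.~Fateev, \emph{Expectation values of local fields for a two-parameter family of integrable models and related perturbed conformal field theories}, Nucl. Phys. B 532 (1998).

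\bibitem{BV} D.~Beliaev and F.~Johansson Viklund, \emph{Some remarks on SLE bubbles and Schramm's two-point formula}, Comm. Math. Phys. 320 (2013).

\bibitem{CFGK} F.~Camia, V.~Foit, A.~Gandolfi and M.~Kleban, \emph{Exact correlation functions in the Brownian Loop Soup}, JHEP 07 (2020), arXiv:1912.00973.

\bibitem{CFGKT} F.~Camia, V.~Foit, A.~Gandolfi and M.~Kleban, \emph{The Brownian loop soup stress-energy tensor}, JHEP 11 (2022), arXiv:2112.00074.

\bibitem{CGK} F.~Camia, A.~Gandolfi and M.~Kleban, \emph{Conformal correlation functions in the Brownian loop soup}, Nucl. Phys. B 902 (2016), arXiv:1501.05945.

\bibitem{DFMS} L.~Dixon, D.~Friedan, E.~Martinec and S.~Shenker, \emph{The conformal field theory of orbifolds}, Nucl. Phys. B 282 (1987).

\bibitem{DF} V.~Dotsenko and V.~Fateev, \emph{Conformal algebra and multipoint correlation functions in 2D statistical models}, Nucl. Phys. B 240 (1984).

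\bibitem{Du} J.~Dub\'edat, \emph{Euler integrals for commuting SLEs}, J. Stat. Phys. 123 (2006).

\bibitem{FL} L.~Field and G.~Lawler, \emph{Reversed radial SLE and the Brownian loop measure}, J. Stat. Phys. 150 (2013).

\bibitem{FW} R.~Friedrich and W.~Werner, \emph{Conformal restriction, highest-weight representations and SLE}, Comm. Math. Phys. 243 (2003).

\bibitem{GC} A.~Gamsa and J.~Cardy, \emph{Correlation functions of twist operators applied to single self-avoiding loops}, J. Phys. A 39 (2006).

\bibitem{HWZ} Y.~Han, Y.~Wang and M.~Zinsmeister, \emph{On the Brownian loop measure}, J. Stat. Phys. 175 (2019), arXiv:1707.00965.

\bibitem{Kn} V.~Knizhnik, \emph{Analytic fields on Riemann surfaces. II}, Comm. Math. Phys. 112 (1987).

\bibitem{KP} K.~Kyt\"ol\"a and E.~Peltola, \emph{Conformally covariant boundary correlation functions with a quantum group}, J. Eur. Math. Soc. 22 (2020).

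\bibitem{LSW} G.~Lawler, O.~Schramm and W.~Werner, \emph{Conformal restriction: the chordal case}, J. Amer. Math. Soc. 16 (2003).

\bibitem{LW} G.~Lawler and W.~Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields 128 (2004).

\bibitem{NW} \c{S}.~Nacu and W.~Werner, \emph{Random soups, carpets and fractal dimensions}, J. London Math. Soc. 83 (2011).

\bibitem{Sch} O.~Schramm, \emph{A percolation formula}, Electron. Comm. Probab. 6 (2001).

\bibitem{SC} J.~Simmons and J.~Cardy, \emph{Twist operator correlation functions in $O(n)$ loop models}, J. Phys. A 42 (2009).

\bibitem{We} W.~Werner, \emph{The conformally invariant measure on self-avoiding loops}, J. Amer. Math. Soc. 21 (2008).

\end{thebibliography}

\end{document}
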